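# Small-data blow-up and the sharp lifespan for the two-fluid Euler–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Ionescu and Pausader proved that small, smooth, irrotational and localized perturbations of a neutral two-fluid plasma in $\mathbb R^3$ stay smooth forever. We prove that this fails without localization. For every $N$ there are irrotational $C_c^\infty$ perturbations, arbitrarily small in $H^N$, that blow up in finite time. For large $N$, the shortest lifespan among irrotational data of size $\varepsilon$ in $H^N$ is exactly of order $\varepsilon^{-2}\log^2(1/\varepsilon)$. The singularity is driven by a conical ion-acoustic wave whose focus moves at the electron sound speed.

## 1. Introduction

We study the two-fluid Euler–Maxwell system on $\mathbb R^3$, normalized as in [BC1]:

$$
\begin{aligned}
&\partial_t n_s+\operatorname{div}(n_sv_s)=0,\\
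&m_s(\partial_tv_s+v_s\cdot\nabla v_s)+n_s^{-1}\nabla p_s(n_s)=\iota_s(E+v_s\times B),\\
&\partial_tE-\operatorname{curl}B=-\sum_s\iota_sn_sv_s,\qquad \partial_tB+\operatorname{curl}E=0 .
\end{aligned}\tag{1.1}
$$

Here $s\in\{e,i\}$, $\iota_e=-1$, $\iota_i=1$, and the pressure laws are smooth with $p_s'>0$. By scaling, the equilibrium density is $1$. Put $\mathsf c_s(n)=(p_s'(n)/m_s)^{1/2}$ and $c_s=\mathsf c_s(1)$. We assume

$$
0<c_i<c_e<1,\qquad p_e''(1)\ge0,\qquad p_i''(1)\ge 0. \tag{1.2}
$$

This is the physical ordering of the two sound speeds and the speed of light. It allows all polytropic exponents $\gamma\ge1$ and includes the setting of [GIP, Theorem 1.1].

Write $\rho_s=n_s-1$ and $U=(\rho_e,\rho_i,v_e,v_i,E,B)$. We call $U$ **admissible** if it satisfies Gauss's law and is irrotational in the generalized sense:

$$
\operatorname{div}E=\rho_i-\rho_e,\qquad B=m_e\operatorname{curl}v_e=-m_i\operatorname{curl}v_i. \tag{1.3}
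$$

The flow preserves these conditions. Data $U_0\in H^N$, $N\ge4$, with positive densities have a maximal solution on an interval $[0,T^*(U_0))$. If $T^*<\infty$, the $C^1$ norm of the solution is unbounded [Maj].

### Previous results

In a neutral gas, small smooth data can form shocks [Sid], and small compactly supported irrotational data always do [KWYY]. Guo [Guo] discovered that plasma oscillations can prevent this. Global results for other one-fluid models followed [GP, GM, IP], and Ionescu and Lie [IL] proved long-time existence for the one-fluid Euler–Maxwell system with vorticity.

For (1.1), the best result is that of Guo, Ionescu and Pausader [GIP]. They prove global regularity for admissible data that are small both in $H^N$, with $N=10^4$, and in a norm modelled on the weight $\langle x\rangle^{1+}$. They also discuss the difficulty of working without weights. Weights can be removed for quadratic Klein–Gordon equations [Sch] and for three-dimensional gravity waves [IPT].

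For general data of size $\varepsilon$, the energy method gives $T^*\gtrsim\varepsilon^{-1}$. Besse and Cheverry [BC1, BC2] describe periodic solutions on that time scale. The blow-up results for plasma models in [GT, QZ] concern data that are large in high Sobolev norms. To our knowledge, no singularity had been obtained from arbitrarily small smooth data under (1.2).

### Results

Set $\Theta(\varepsilon)=\varepsilon^{-2}\log^2(1/\varepsilon)$.

**Theorem 1.** *Assume (1.2). There is $N_0$ such that, for every integer $N\ge4$, there are $C,\varepsilon_0>0$ for which the following hold when $0<\varepsilon<\varepsilon_0$.*

*(a) There is an admissible $U_0\in C_c^\infty(\mathbb R^3)$, supported in the ball $|x|\le C\Theta(\varepsilon)$, such that*
$$\|U_0\|_{H^N}\le\varepsilon,\qquad T^*(U_0)\le C\,\Theta(\varepsilon).$$
*The same bound on $T^*$ holds for all data that agree with $U_0$ on that ball.*

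*(b) If $N\ge N_0$, every admissible $U_0$ with $\|U_0\|_{H^N}\le\varepsilon$ satisfies $T^*(U_0)\ge\Theta(\varepsilon)/C$.*

**Corollary 2.** *Let $N\ge4$.*

1. *For every $\alpha<1/2$ there are admissible blow-up data with $\|\langle x\rangle^\alpha U_0\|_{H^N}$ arbitrarily small.*
2. *Blow-up data are dense among admissible $H^N$ data with positive densities. In particular, every global solution of [GIP] is unstable in $H^N$.*
3. *On a cubic torus of large period $D$ there are smooth admissible blow-up data of $H^N$ norm $O(D^{-1/2}\log D)$.*

We do not treat arbitrarily small data on a fixed torus, or strongly localized data with vorticity.

### The mechanism

Ion-acoustic waves are slower than electron sound. A conical superposition of them can therefore have a focus that moves at exactly the speed $c_e$. Maintaining amplitude $a$ at the focus for a time $T$ costs an $H^N$ norm of order $aT^{1/2}$. An electron pulse riding on the focus is compressed by the factor $e^{aT}$.

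If $aT=K\log(1/a)$, the cost tends to zero while the compression is an arbitrary power of $1/a$. At such short wavelengths plasma dispersion is negligible, and the pulse steepens as in a neutral gas.

We construct this process backwards in time, so the conical wave becomes a rarefaction that smooths a nearly singular pulse. The main obstacle is that general energy estimates lose a large power of the compression factor, whereas each step of the construction gains only one power. We choose the wave to be almost expansive at every point and in every direction. The linearized flow then loses only a power of $a$ that is independent of $K$ (Proposition 6.1).

Conical waves with a fast focus are the X-waves of acoustics [LG]. The favourable sign of an expansion goes back to Serre [Ser] and Grassin [Gra]. We also use weakly nonlinear geometric optics [HK], high-order approximate solutions as in [Gre], and Lax's Riccati argument [Lax]. A related resonant transport effect gives large finite Sobolev norm growth in other quasilinear equations [MM, LMMT].

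## 2. Preliminaries

The system is invariant under $(t,v_s,B)\mapsto(-t,-v_s,-B)$. We also use the standard uniqueness theorem in cones for symmetric hyperbolic systems. Suppose that two $C^1$ solutions agree on the base of a truncated cone $\{|x-x_0|\le R-2|t|\}$, and that one of them is small in $L^\infty$ there. Then they agree in the cone.

Equip $\mathbb R^{14}$ with the inner product defined by
$$|U|^2=\sum_s m_s(c_s^2\rho_s^2+|v_s|^2)+|E|^2+|B|^2 .$$
Define $h_s$ by $h_s(0)=0$ and $h_s'(\rho)=\mathsf c_s(1+\rho)^2/(1+\rho)$. The energy density is
$$H(U)=\sum_sm_s\Big(\tfrac12n_s|v_s|^2+\int_0^{\rho_s}h_s\Big)+\tfrac12(|E|^2+|B|^2).$$
Its gradient $F$ and the linearized operator $L$ are
$$
\begin{aligned}
F(U)&=\big(c_s^{-2}(h_s+\tfrac12|v_s|^2),\ n_sv_s,\ E,\ B\big),\\
LU&=\Big(-\operatorname{div}v_s,\ -c_s^2\nabla\rho_s+\frac{\iota_s}{m_s}E,\ \operatorname{curl}B-\sum_s\iota_sv_s,\ -\operatorname{curl}E\Big).
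\end{aligned}
$$
The matrix $F'(U)$ is symmetric, and $Q(U):=F(U)-U$ vanishes to second order at $0$. We have $L=\sum_{j=1}^3L^j\partial_j+L^0$, with $L^j$ symmetric and $L^0$ skew. The range of $L$ consists of admissible functions. For admissible $U$, system (1.1) is equivalent to

$$\operatorname{Res}(U):=\partial_tU-LF(U)=0. \tag{2.1}$$

**Lemma 2.1.** *Let $U$ and $U'$ be small in $L^\infty$, and let $\operatorname{Res}(U)=0$. Then*
$$\|U(t)\|_{H^m}\le C_m\|U(0)\|_{H^m}\exp\Big(C_m\int_0^t\|\nabla_{t,x}U\|_\infty\Big).$$
*The difference $u=U-U'$ satisfies*
$$\|u(t)\|_{2}\le C\Big(\|u(0)\|_2+\int_0^t\|\operatorname{Res}(U')\|_2\Big)\exp\Big(C\int_0^t\big(\|\partial_tU\|_\infty+\|\partial_tU'\|_\infty\big)\Big).$$

*Proof.* With $\tilde G=\int_0^1F'(U'+su)\,ds$, we have $\partial_tu=L(\tilde Gu)-\operatorname{Res}(U')$. Since $L$ is skew,
$$\frac d{dt}\langle\tilde Gu,u\rangle=\langle(\partial_t\tilde G)u,u\rangle-2\langle\tilde Gu,\operatorname{Res}(U')\rangle .$$
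This gives the second estimate. Taking $U'=0$ gives the first for $m=0$.

For $1\le|\alpha|\le m$, write $\partial_t\partial^\alpha U=L(F'(U)\partial^\alpha U+R_\alpha)$. Moser's commutator estimate gives $\|R_\alpha\|_{H^1}\le C\|\nabla U\|_\infty\|U\|_{H^m}$, and the same computation applies. ∎

**Lemma 2.2.** *For $R\ge1$ and admissible $U$, there is an admissible $\mathcal K_RU$ that equals $U$ for $|x|\le R$, vanishes for $|x|\ge2R$, and satisfies*
$$\|\mathcal K_RU\|_{H^m(|x|>R)}\le C_m\|U\|_{H^m(R<|x|<2R)} .$$

*Proof.* Write $m_ev_e+m_iv_i=\nabla\psi$, with $\psi$ of mean zero on the annulus. Multiply $\rho_e,E,v_i,\psi$ by a cutoff $\chi_R$ at scale $R$. Then recover $\rho_i,B,v_e$ from (1.3) and this identity. The result differs from $\chi_RU$ by multiples of $\nabla\chi_R\cdot E$, $\nabla\chi_R\times v_i$ and $\psi\nabla\chi_R$. Poincaré's inequality controls the last term. ∎

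## 3. Linear waves and the lower bound

Let $\varrho=|k|$. On admissible functions, the eigenvalues of the symbol of $L$ are $\pm i\Lambda$, $\pm i\Lambda_e$ and $\pm i\Lambda_b$. The transverse branch is $\Lambda_b^2=\varrho^2+1/m_e+1/m_i$. The longitudinal branches $\Lambda^2<\Lambda_e^2$ are the eigenvalues of
$$
\begin{pmatrix}c_e^2\varrho^2+1/m_e&-1/\sqrt{m_em_i}\\-1/\sqrt{m_em_i}&c_i^2\varrho^2+1/m_i\end{pmatrix}.
$$
This follows from the second-order equations for $\sqrt{m_s}\rho_s$ and for the divergence-free part of $E$.

The two eigenvalues are simple, and their derivatives with respect to $\varrho^2$ lie in $[c_i^2,c_e^2]$. The smaller one is concave in $\varrho^2$ and vanishes at $0$, with slope
$$c_a^2=\frac{m_ec_e^2+m_ic_i^2}{m_e+m_i}.$$
From now on we write $c=c_e$. The ion-acoustic branch therefore satisfies

$$c_i\varrho\le\Lambda\le c_a\varrho,\qquad 0<\Lambda'\le c_a<c. \tag{3.1}$$

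All three branches are analytic on $[0,\infty)$ and have positive derivative for $\varrho>0$. At infinity each has a convergent expansion $\alpha\varrho+\alpha'/\varrho+\cdots$ with $\alpha,\alpha'>0$.

Let $f_\perp$ denote the transverse part of $f$: drop the densities and apply the Leray projector to each vector field. This projection commutes with $L$.

**Lemma 3.1.** *There are $q\in[6,\infty)$ and $m_0$ such that, for admissible $f$,*

$$\|e^{tL}f\|_{L^2_tL^q_x}\le C\|f\|_{H^{m_0}}, \tag{3.2}$$

$$\int_{\mathbb R}\|e^{tL}f_\perp\|^2_{L^2(|x-cte_3|\le R)}\,dt\le C_R\|f_\perp\|_2^2 . \tag{3.3}$$

*Proof.* The spectral projections are orthogonal, so it suffices to consider $e^{it\Lambda_*(|D|)}$ for each branch $\Lambda_*$. We claim that, for large $m_0$, the kernel of $e^{it\Lambda_*}\langle D\rangle^{-2m_0}$ is $O(\langle t\rangle^{-1-\gamma})$ for some $\gamma>0$. It is bounded, so assume $|t|\ge1$. Fix a small $\gamma_1>0$.

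For $|x|\ge\gamma_1|t|$, write the kernel as
$$\frac{C}{|x|}\int_0^\infty e^{it\Lambda_*}\sin(\varrho|x|)\,\varrho\langle\varrho\rangle^{-2m_0}\,d\varrho .$$
The function $\Lambda_*''$ has finitely many zeros, all of finite order, and $|\Lambda_*''|\gtrsim\varrho^{-3}$ at infinity. Van der Corput's lemma on intervals of bounded length proves the claim in this region.

For $|x|\le\gamma_1|t|$, use polar coordinates. Two integrations by parts in $\varrho$ give $O(t^{-2})$ wherever $\Lambda_*'\ge2\gamma_1$, with no boundary terms because of the factor $\varrho^2$. What remains is a neighbourhood of $k=0$ for $\Lambda_e$ and $\Lambda_b$. There the Hessian is nondegenerate, which gives $O(|t|^{-3/2})$.

Choose $q\ge6$ with $(1+\gamma)(1-2/q)>1$. By interpolation, the $L^{q'}\to L^q$ norm is integrable in time. The $TT^*$ argument gives (3.2).

For bounded frequencies, (3.3) follows from (3.2). At high frequencies the phase in the moving frame, $\varphi=\pm\Lambda_b-ck_3$, satisfies $|\nabla\varphi|\ge(1-c)/2$. Split these frequencies into six sets, on each of which some $\pm\partial_j\varphi$ is at least $(1-c)/4$. On such a set, $k_j\mapsto\varphi$ is injective because $\Lambda_b$ is convex. Plancherel's theorem in $t$ and the other two space variables bounds the $L^\infty_{x_j}L^2$ norm. This proves (3.3). ∎

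Define $\vartheta\in(\frac12,\frac34]$ and $\delta\in(0,\frac1{16}]$ by
$$\frac14=\frac\vartheta q+\frac{1-\vartheta}2,\qquad \vartheta=\frac12+4\delta .$$

**Proof of Theorem 1(b).** Take $N_0=4(m_0+3)$, and let $t\le b\,\Theta(\varepsilon)$. Assume on $[0,t]$ that $U$ is small in $L^\infty$ and that $\|U\|_{L^2W^{2,q}}\le C_0\varepsilon$. Then
$$\int_0^t\|\nabla_{t,x}U\|_\infty\le C\varepsilon t^{1/2}\le Cb^{1/2}\log(1/\varepsilon).$$
For small $b$, Lemma 2.1 gives $\|U\|_{H^N}\le C\varepsilon^{1-\delta}$. Interpolation gives $\|U\|_{W^{m_0+3,4}}\le C\|U\|_{L^q}^\vartheta\|U\|_{H^N}^{1-\vartheta}$. Hence
$$\|LQ(U)\|_{L^1H^{m_0+2}}\le C\|U\|^2_{L^2W^{m_0+3,4}}\le Ct^{1/2-4\delta}\varepsilon^{2-2\delta}=o(\varepsilon).$$
If $C_0$ was chosen large, Duhamel's formula and (3.2) improve the bootstrap assumption. The solution therefore exists up to time $b\,\Theta(\varepsilon)$. ∎

## 4. A conical rarefaction wave

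Write $x=(y,x_3)$. The electron characteristic speed in the direction $\nu$, and its linearization at $(U,\nu)=(0,e_3)$ with respect to $U$, are
$$\lambda(U,\nu)=v_e\cdot\nu+\mathsf c_e(n_e)|\nu|,\qquad w[U]=v_{e,3}+\mathsf c_e'(1)\rho_e .$$
The ion-acoustic plane wave is $\Pi(k)e^{i(k\cdot x-\Lambda t)}$, where $\Pi(k)$ has components
$$\rho_e=1,\quad\rho_i=1+m_e(c^2|k|^2-\Lambda^2),\quad v_s=\frac{\rho_s\Lambda k}{|k|^2},\quad E=-\frac{i(\rho_i-1)k}{|k|^2},\quad B=0.$$

For $\xi\in\mathbb R^2\setminus\{0\}$ and $\Omega\in\mathbb R$, define $k=(\xi,k_3)$ by
$$\Lambda(|k|)-ck_3=\Omega .$$
By (3.1), $k_3$ is unique, smooth and radial in $\xi$. It satisfies $\partial k_3/\partial|\xi|>0$ and $|\partial_\Omega k_3|\asymp1$.

Let $b(\xi,\Omega)$ be smooth and bounded with all its derivatives, and supported where $\xi$ lies in a compact subset of $\mathbb R^2\setminus\{0\}$. For real $h$, put $\hat h(\Omega)=\int e^{i\Omega s}h(s)\,ds$ and
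$$
\begin{aligned}
W_{b,\Omega}(x)&=\int b(\xi,\Omega)\Pi(k)e^{ik\cdot x}\,d\xi,\\
\mathcal T_bh(t,x)&=\operatorname{Re}\frac1{2\pi}\int\hat h(\Omega)e^{-i\Omega t}\,W_{b,\Omega}(x-cte_3)\,d\Omega .
\end{aligned}
$$
Then $\mathcal T_bh$ is an admissible solution of $\partial_tU=LU$. Since $|k|\lesssim\langle\Omega\rangle$ on the support of $b$, Plancherel's theorem gives

$$\|\mathcal T_bh(t)\|_{H^m}\le C_{b,m}\|h\|_{H^{m+2}(\mathbb R)}. \tag{4.1}$$

For fixed $\Omega$, the surface of revolution $\xi\mapsto k$ has a nonvanishing principal curvature. By stationary phase [St, Chapter VIII], every derivative of $W_{b,\Omega}$ is $O(\langle x\rangle^{-1/2})$, locally uniformly in $\Omega$. Consequently $\Omega\mapsto W_{b,\Omega}$ is continuous with values in every $W^{m,\infty}(\mathbb R^3)$.

**Lemma 4.1.** *There is $C$ with the following property. For each $\eta\in(0,1)$ there is a compactly supported $b$ such that $W=\operatorname{Re}W_{b,0}$ satisfies*

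$$\|\nabla W\|_\infty\le C,\qquad \nabla v_s[W]\ge-\eta\,\mathrm{Id}\quad\text{on }\mathbb R^3\quad(s=e,i), \tag{4.2}$$

$$w[W](y,0)=0,\qquad\partial_3w[W](0)=1. \tag{4.3}$$

*Proof.* Choose $f\in C_c^\infty(0,\infty)$ with $f\ge0$ and $\int f=1$, within $\eta$ in $L^1$ of $\sqrt{2/\pi}\,e^{-\varrho^2/2}$. Its cosine transform satisfies
$$\tilde f(z):=\int_0^\infty f(\varrho)\cos(\varrho z)\,d\varrho\ge-\eta .$$
For large $R$, put $b=-iR\,f(R|\xi|)|\xi|^{-2}\chi_0(\Omega)$, where $\chi_0\in C_c^\infty$ and $\chi_0(0)=1$. The symmetry $\xi\mapsto-\xi$ gives $w[W](y,0)=0$. Also $\|\nabla W\|_\infty\le C\int|b||k|\,d\xi\le C$, uniformly in $f$ once $R$ is large.

With $\xi=\varrho\omega/R$ and $\Omega=0$,
$$\nabla v_s[W](Rx)=\int_{S^1}\int_0^\infty f(\varrho)\,\frac{\Lambda\,\rho_s[\Pi(k)]}{|\xi|}\,\frac{k\otimes k}{|k|^2}\cos(Rk\cdot x)\,d\varrho\,d\omega .$$
As $R\to\infty$, the vector $Rk$ converges smoothly to $\varrho(\omega,\tau)$, where $\tau=c_a/\sqrt{c^2-c_a^2}$. Moreover $\rho_s[\Pi]\to1$ and $\Lambda/|\xi|\to c\tau$. The limiting surface is a cone, so the decay in $x$ is uniform in $R$. The integral therefore converges uniformly on $\mathbb R^3$ to
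$$\frac{c\tau}{1+\tau^2}\int_{S^1}(\omega,\tau)\otimes(\omega,\tau)\,\tilde f(\omega\cdot y+\tau x_3)\,d\omega\ \ge-C\eta\,\mathrm{Id}.$$
Finally, $\partial_3w[W](0)\to2\pi\tau\,(c_a^2/c+\mathsf c_e'(1))$. This limit is positive and independent of $\eta$. Fix $R$ large, normalize $b$, and rename $\eta$. ∎

The velocities of $W$ are gradients. We write $v_e[W]=\nabla\phi$, where $\phi$ and all its derivatives are bounded.

## 5. The nonlinear background

Let $K$ be large, and take $b$ and $W$ from Lemma 4.1 with $\eta=1/K$. Fix $\chi\in C_c^\infty(\frac12,1)$ with $\chi\ge0$ and $\int\chi=1$. For small $a>0$, define
$$T=\frac Ka\log\frac1a,\qquad A=aT^{1/2},\qquad r=a^\delta,\qquad\kappa(t)=a\chi(t/T),$$
$$\ell_0=\frac{a^K}4,\qquad\ell(t)=\ell_0\exp\int_0^t\kappa .$$
The function $\ell$ will be the width of the pulse. It is nondecreasing, and $\ell(T)=1/4$.

**Convention.** The parameter $a$ is chosen last. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $a\to0$ and may depend on $K$. Constants denoted by $C$ are independent of both $K$ and $a$.

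The pulse will travel along the **front**
$$x_3=ct+Z(t,y),\qquad Z=c^{-1}\kappa(t)\phi(y,0).$$
This choice of $Z$ cancels the sideways drift of the rays. With $\nu=(-\nabla_yZ,1)$, the front is characteristic for $U$ where the following defect vanishes:
$$\mathcal D[U](t,y)=\lambda\big(U(t,y,ct+Z),\nu\big)-c-\partial_tZ .$$

**Proposition 5.1.** *Fix $K$, $M\ge2$ and $m_*$. For small $a$ there is a smooth $\bar U$ on $[0,T]\times\mathbb R^3$ with the following properties. The bounds in (B1) and (B2) hold for all space-time derivatives of order at most $m_*$.*

- **(B1)** *$\bar U=O(A)$ and $\operatorname{Res}(\bar U)=O(a^M)$ in $L^\infty_t(L^2\cap L^\infty)$.*
- **(B2)** *$\bar U=\kappa(t)W(x-cte_3)+\bar U_1$. The remainder $\bar U_1$ is $o(\log(1/a))$ in $L^1_tL^\infty_x$, and is $O(a^{2\delta})$ in $L^1_tL^\infty(|x-cte_3|\le2)$.*
- **(B3)** *$\mathcal D[\bar U]=0$ for $|y|\le r$.*
- **(B4)** *$\bar U=0$ for $t+|x|\le10$. There is an admissible $\bar U_0\in H^\infty$, vanishing for $|x|\le10$, with $\|\bar U_0-\bar U(0)\|_{H^{m_*}}=O(a^M)$.*

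*Proof.* **Step 1: norms.** Write $f=O_X(A')$ if each space-time derivative of $f$ is $O(A')$ in $L^\infty_tL^2\cap L^2_tL^q$. By Sobolev embedding, this also controls $L^\infty_tL^\infty$ and $L^2_tL^\infty$. Define $O_Y$ in the same way using $L^1_tL^2$. Then $O_Y(A')$ implies $O_X(A')$.

If $f=O_X(A')$, then $\|f\|_{L^2L^4}=O(T^{(1-\vartheta)/2}A')$. Also $T^{1-\vartheta}A=aT^{1-4\delta}=O(a^{3\delta})$. So, for $U=O_X(A)$ and $d=O_X(A')$ with $A'\le A$,

$$Q(U+d)-Q(U)=O_Y(a^{3\delta}A'). \tag{5.1}$$

Since $Z=O(a)$ and $A=O(a^{3\delta})$, we also have

$$\mathcal D[U+d]-\mathcal D[U]=w[d](t,y,ct)+O(a^{3\delta}A')\quad\text{in }L^2_tL^\infty_y, \tag{5.2}$$

with all derivatives.

**Step 2: prescribing jets on the axis.** Fix a large $J$. For $|\alpha|\le J$, choose $\varphi_\alpha\in C_c^\infty(1<|\xi|<2)$ such that $\int(i\xi)^\beta\varphi_\alpha\,d\xi=\delta_{\alpha\beta}$ for $|\beta|\le J$. Choose a smooth real $\chi_+$ that vanishes for $\Omega\ge c_i/2$ and satisfies $\chi_+(\Omega)+\chi_+(-\Omega)=1$.

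On the support of $\chi_+\varphi_\alpha$ we have $ck_3=\Lambda-\Omega\ge\Lambda/2$. Hence
$$w[\Pi(k)]=\frac{\Lambda k_3}{|k|^2}+\mathsf c_e'(1)\ge\frac{c_i^2}{2c}.$$
Put $b_\alpha=2\chi_+\varphi_\alpha/w[\Pi]$. For real $h$ and $|\beta|\le J$,

$$\partial_y^\beta w[\mathcal T_{b_\alpha}h](t,0,ct)=\delta_{\alpha\beta}\,h(t). \tag{5.3}$$

**Step 3: a quiet region.** Call a function *quiet* if, for some $\theta>0$, all its derivatives are $O(a^\infty)$ on $\{t+|x|\le\theta T\}$. For functions of $t$ alone, use $\{t\le\theta T\}$. Duhamel integration preserves quietness, by finite propagation speed.

Let $h$ be quiet, supported in $[-1,T+1]$, and bounded in each $H^m$. We claim that $\mathcal T_{b'}h$ is quiet for any fixed $b'$ as in Section 4. By (4.1), we may assume that $h$ is supported in $s\ge\theta T/2$. The integral defining $\mathcal T_{b'}h$ has phase
$$\Omega(s-t)+\xi\cdot y+k_3(x_3-ct).$$
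If $t+|x|\le\theta'T$ with $\theta'$ small, its first $\Omega$-derivative is at least $\theta T/4$, and its higher ones are $O(T)$. Repeated integration by parts proves the claim. To ensure convergence for large $\Omega$, first write $\hat h$ as $(1+\Omega^2)^{-j}$ times the transform of $(1-\partial_s^2)^jh$.

**Step 4: iteration.** Let $U^0=\mathcal T_b\kappa$. It is admissible and quiet, and it is $O_X(A)$ by (4.1) and (3.2). In the moving frame,
$$U^0-\kappa W=\operatorname{Re}\frac a{2\pi}\int\hat\chi(\omega)e^{-i\omega t/T}\,(W_{b,\omega/T}-W_{b,0})\,d\omega .$$
With all its derivatives, this is $o(a)$ uniformly and $O(a/T)$ on bounded sets. Thus $U^0$ satisfies (B2). By (4.3), $\mathcal D[U^0]=O(a^2)$ for $|y|\le1$, with all derivatives.

Put $A_j=Aa^{3\delta(j+1)}$. Suppose that $U^j=O_X(A)$ is admissible and quiet, and that
$$\operatorname{Res}(U^j)=O_Y(A_j),\qquad\|\partial_y^\alpha\mathcal D[U^j](\cdot,0)\|_{H^m(0,T)}=O(A_j)$$
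for $|\alpha|\le J$ and every $m$. This holds for $j=0$. Define
$$d=-\int_0^te^{(t-s)L}\operatorname{Res}(U^j)(s)\,ds,\qquad h_\alpha(t)=\partial_y^\alpha\mathcal D[U^j](t,0)+\partial_y^\alpha w[d](t,0,ct).$$
Then $d=O_X(A_j)$ by (3.2). Extend $h_\alpha$ to $[-1,T+1]$ by a Sobolev extension operator that acts locally near the endpoints, and put
$$U^{j+1}=U^j+d-\sum_{|\alpha|\le J}\mathcal T_{b_\alpha}h_\alpha .$$
The increment is admissible, quiet and $O_X(A_j)$. Equations (5.1)–(5.3) give the induction hypothesis for $j+1$. In $L^1_tL^\infty_x$, the difference $U^J-U^0$ is $O(T^{1/2}A_0)=O(a^{2\delta})$. So $U^J$ satisfies (B2).

**Step 5: final adjustments.** Multiply $U^J$ by a fixed function that vanishes for $t+|x|\le30$ and equals $1$ outside a compact set. This is an $O(a^\infty)$ change.

Next subtract from $v_{e,3}$ the resulting defect $\mathcal D$, multiplied by cutoffs equal to $1$ on $|y|\le r$ and on $|x_3-ct|\le1$. This gives (B3) and changes nothing for $t\le10$. By Taylor's formula in $y$, the change is $O(r^{J-2m_*})$ in $C^{m_*}$.

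Take $J$ large and call the result $\bar U$. For (B4), put $\bar U_0=U^J(0)-\mathcal K_{10}U^J(0)$. ∎

## 6. The linearized flow

Let $G=F'(\bar U)$. The point of the next estimate is that its exponent does not depend on $K$.

**Proposition 6.1.** *Let $m_0+1\le m\le m_*-2$. If $\partial_tu=L(Gu+f)$ and $u(0)=0$, then for small $a$*
$$\sup_{[0,T]}\|u\|_{H^m}\le a^{-C_m}\int_0^T\|f\|_{H^{m+1}}\,dt .$$

*Proof.* The function $u=(\rho_s,v_s,E,B)$ is admissible. We omit $f$ until Step 3.

An *error term* is an integral $\int\beta\,u_1u_2\,dx$ in which:

- $|\beta|\le C_m\sum_{j\le m+1}|\nabla^j\bar U|$;
- $u_1$ is a derivative of $u$ of order at most $m$;
- $u_2$ is either a derivative of $u$ of order at most $m-1$, or a component of $\nabla^m(E,B)$.

We write $\simeq$ for equality modulo expressions that give error terms after multiplication by the weights below and integration.

**Step 1: the principal terms.** Fix a species. Put $\bar c=\mathsf c_s(\bar n)$, $g=\bar c^2/\bar n$ and $D_t=\partial_t+\bar v\cdot\nabla$. The equations are
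$$\partial_t\rho+\operatorname{div}(\bar nv+\rho\bar v)=0,\qquad\partial_tv+\nabla(g\rho+\bar v\cdot v)=\frac{\iota_s}{m_s}E .$$
For $I\in\{1,2,3\}^m$, let $R_I=\partial_I\rho$ and $V_{Ij}=\partial_Iv_j$. Repeated indices are summed, and $I'$ has length $m-1$. Since $\operatorname{curl}v$ is a multiple of $B$, the tensor $V$ is fully symmetric modulo $\nabla^{m-1}B$. Leibniz's rule gives
$$
\begin{aligned}
\tfrac12D_t|R|^2+\bar nR_I\partial_jV_{Ij}&\simeq-(m+1)\partial_j\bar n\,R_IV_{Ij}-(\operatorname{div}\bar v)|R|^2-m\,\partial_i\bar v_j\,R_{iI'}R_{jI'},\\
\tfrac12D_t|V|^2+gV_{Ij}\partial_jR_I&\simeq-(m+1)\partial_jg\,R_IV_{Ij}-(m+1)\partial_i\bar v_j\,V_{Ii}V_{Ij}+\frac{\iota_s}{m_s}V\cdot\nabla^mE .
\end{aligned}
$$
In the first line we used
$$\partial_i\bar n\,(\partial_i\partial_{I'}\rho)(\partial_j\partial_{I'}v_j)\simeq\partial_i\bar n\,(\partial_j\partial_{I'}\rho)(\partial_i\partial_{I'}v_j)\simeq\partial_i\bar n\,R_IV_{Ii},$$
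which follows from integration by parts and the symmetry of $V$.

Multiply the two lines by $\mu g$ and $\mu\bar n$ respectively, where $\mu=(\bar c/c_s)^{2m}$, and integrate. The total coefficient of $R_IV_{Ij}$ is
$$\partial_j(\mu\bar c^2)-(m+1)\mu\,\partial_j(\bar c^2)=0 .$$
Let $\gamma=\bar n\,\mathsf c_s'(\bar n)/\bar c$. By (B1), $D_t\bar n=-\bar n\operatorname{div}\bar v+O(a^M)$. Up to $O(a^M)\|u\|^2_{H^m}$, we obtain

$$
\begin{aligned}
\frac12\frac d{dt}\int\mu\big(g|R|^2+\bar n|V|^2\big)\simeq&-\int\mu g\Big((m+1)\gamma(\operatorname{div}\bar v)|R|^2+m\,\partial_i\bar v_jR_{iI'}R_{jI'}\Big)\\
&-\int\mu\bar n\Big(m\gamma(\operatorname{div}\bar v)|V|^2+(m+1)\partial_i\bar v_jV_{Ii}V_{Ij}\Big)\\
&+\frac{\iota_s}{m_s}\int V\cdot\nabla^mE .
\end{aligned}\tag{6.1}
$$

Define
$$\mathcal E=\|u\|_2^2+\|\nabla^m(E,B)\|_2^2+\sum_sm_s\int\mu_s\big(g_s|R_s|^2+\bar n_s|V_s|^2\big)\ \asymp\ \|u\|_{H^m}^2 .$$
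The last terms in (6.1) cancel the derivative of the Maxwell energy, modulo error terms. The derivative of $\|u\|_2^2$ consists of error terms.

By (1.2), $\gamma\ge-C|\bar\rho|$. By (4.2) and (B2), the first two lines on the right of (6.1) are therefore at most

$$\big(C_m\eta a+\omega(t)\big)\mathcal E,\qquad\text{where }\omega\ge0,\quad\int_0^T\omega=o(\log(1/a)). \tag{6.2}$$

**Step 2: the error terms.** Choose $R_0$ so that $\sum_{j\le m+1}|\nabla^jW|\le\eta$ for $|x|\ge R_0$. Let $\mathbb B_t=\{|x-cte_3|\le R_0\}$. The error terms are bounded by (6.2) plus
$$O(a)\,\|u\|_{H^m}\|u_2\|_{L^2(\mathbb B_t)}.$$
We have $B=B_\perp$, and Gauss's law gives $\|E-E_\perp\|_{H^{m+1}}\le C\|u\|_{H^m}$. Interpolation on the ball then shows that, for any $\eta'>0$,
$$\|u_2\|_{L^2(\mathbb B_t)}\le\eta'\|u\|_{H^m}+O_{\eta'}(1)\,\Xi(t)^{1/2},\qquad\Xi=\|u\|^2_{L^q}+\|u_\perp\|^2_{H^m(\mathbb B_t)} .$$
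Choosing $\eta'$ small, depending on $K$ and $m$, bounds the error terms by (6.2) plus $O(a)\,\Xi$.

**Step 3: conclusion.** Restore $f$ and put $\mathsf F=\int_0^T\|f\|_{H^{m+1}}$. Since $\eta aT=\log(1/a)$, we have shown that

$$\mathcal E'\le\Gamma'\mathcal E+O(a)\,\Xi+C\|f\|_{H^{m+1}}\mathcal E^{1/2}, \tag{6.3}$$

where $\Gamma$ is increasing, $\Gamma(0)=0$ and $\Gamma(T)\le C_m\log(1/a)$.

Now regard $L((G-\mathrm{Id})u)$ as a source for the free equation. Its $H^{m-1}$ norm is at most $C\|\bar U\|_{W^{m,\infty}}\|u\|_{H^m}$. Its transverse part is the projection of the current $-\sum\iota_s(\bar\rho_sv_s+\rho_s\bar v_s)$, which obeys the same bound in $H^m$. Lemma 3.1, Minkowski's inequality and (B2) give
$$\int_0^t\Xi\le O(\log^2(1/a))\Big(\sup_{[0,t]}\mathcal E+\mathsf F^2\Big).$$
Let $Y=\sup_{[0,T]}e^{-\Gamma}\mathcal E$. Integration by parts in time yields
$$\int_0^Te^{-\Gamma}\Xi\le(1+\Gamma(T))\sup_t\Big(e^{-\Gamma(t)}\int_0^t\Xi\Big)=O(\log^3(1/a))(Y+\mathsf F^2).$$
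Thus (6.3) gives $Y\le o(1)(Y+\mathsf F^2)+C\mathsf FY^{1/2}$. Hence $Y\le C\mathsf F^2$, which proves the proposition. ∎

## 7. A thin pulse on the front

We seek a perturbation of the form $L\Psi$, which is automatically admissible. Put
$$\mathcal M=G^{-1}\partial_t-L,\qquad\mathcal Q(V)=G^{-1}\big(F(\bar U+V)-F(\bar U)-GV\big),$$
and $\mathcal N(\Psi)=\mathcal M\Psi-\mathcal Q(L\Psi)$. Then

$$\operatorname{Res}(\bar U+L\Psi)=\operatorname{Res}(\bar U)+L\big(G\,\mathcal N(\Psi)\big). \tag{7.1}$$

A quantity is **moderate** if it is at most $a^{-C}$ for small $a$, with $C$ independent of $K$. For example, $T$ and $1/r$ are moderate, but $1/\ell_0$ is not. Once $K$ is large, the product of $\ell_0$ with a given moderate quantity is $o(1)$.

### 7.1. Coordinates

Start with $(t,y,z)$, where $z=x_3-ct-Z$. Writing $L(\nu)=\sum\nu_jL^j$, we have
$$\mathcal M=G^{-1}\partial_t-L^1\partial_1-L^2\partial_2-L^0+\mathcal A\,\partial_z,\qquad\mathcal A=-(c+\partial_tZ)G^{-1}-L(\nu).$$
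The eigenvalues of $-F'(U)L(\nu)$ are $0$, $\pm|\nu|$ and $v_s\cdot\nu\pm\mathsf c_s(n_s)|\nu|$. Near $(0,e_3)$, the eigenvalue $\lambda(U,\nu)$ is therefore simple. Let $\mathbf r_*$ be a smooth eigenvector with $\mathbf r_*\cdot F'(U)^{-1}\mathbf r_*=1$.

Choose its sign so that, at rest, $\mathbf e_0:=L^3\mathbf r_*=-c\,\mathbf r_*$ has components
$$\rho_e=\alpha_0>0,\qquad v_e=\alpha_0ce_3,$$
all others being zero. Evaluate $\mathbf r_*$ on the front, so that it depends only on $(t,y)$. By (B3), $\mathcal A\mathbf r_*=0$ at $z=0$ for $|y|\le r$.

Differentiate $(\lambda F'(U)^{-1}+L(\nu))\mathbf r_*=0$ with respect to $(U,\nu)$ and pair with $\mathbf r_*$. At $z=0$ this gives
$$X_j:=-\mathbf r_*\cdot L^j\mathbf r_*=\partial_{\nu_j}\lambda\quad(j=1,2),\qquad\kappa_*:=\mathbf r_*\cdot(\partial_z\mathcal A)\mathbf r_*=\partial_z\big[\lambda(\bar U,\nu)\big].$$
Since $L^0$ is skew, for scalar $g$ we obtain
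$$\mathbf r_*\cdot\mathcal M(g\mathbf r_*)=(\partial_t+X\cdot\nabla_y+\kappa_*z\partial_z+d_*)g+O(z^2)\partial_zg+O(z)(\partial_tg,g).$$
Here $d_*=\mathbf r_*\cdot G^{-1}\partial_t\mathbf r_*+\frac12\operatorname{div}X$, evaluated on the front.

We have $X=\bar v_{e,y}-\mathsf c_e(\bar n_e)\nabla Z/|\nu|$. The terms linear in $\kappa$ cancel, by the choice of $Z$. Also, $\kappa W$ depends on time along the front only through $\kappa$ and $Z$. It follows from (B2) that $X$, $d_*$ and their derivatives are $O(a^{2\delta})$ in $L^1_tL^\infty(|y|\le r)$. By (4.3), the norm of $\kappa_*-\kappa$ in that space is $O(raT+a^{2\delta})=o(1)$. Its derivatives are moderate.

Let $y=Y(t,y')$ be the flow of $X$. It moves points by $O(a^{2\delta})=o(r)$, so it is defined for $|y'|\le r/2$. Integrating along this flow, set
$$\Upsilon=\exp\int_0^t(\kappa_*-\kappa),\qquad\zeta=\frac z\Upsilon,\qquad\mathbf r=e^{-\int_0^td_*}\,\mathbf r_*,\qquad\mathbf l=e^{\int_0^td_*}\,\mathbf r_* .$$
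The exponential factors are $1+o(1)$. The change of coordinates to $(t,y',\zeta)$ and its inverse have moderate derivatives for $|\zeta|\le1$. It turns $\partial_t+X\cdot\nabla_y+\kappa_*z\partial_z$ into $\partial_t+\kappa\zeta\partial_\zeta$. For $t\le1$, the new coordinates are simply $(t,y,x_3-ct)$.

On the front, put
$$\mathbf e=\Upsilon^{-1}L(\nu)\mathbf r,\qquad\mathcal A_0=\Upsilon^{-1}\mathcal A,\qquad\mathcal Q_2=\mathcal Q''(0),\qquad\beta=-\mathbf l\cdot\mathcal Q_2[\mathbf e,\mathbf e].$$
The symmetric matrix $\mathcal A_0$ has kernel $\mathbb R\mathbf l$, and its other eigenvalues are bounded away from zero. Let $\mathcal A_0^\#$ be its inverse on $\mathbf l^\perp$, extended by zero. We have $\mathbf e=\mathbf e_0+o(1)$ and $\beta=\beta_0+o(1)$, where
$$\beta_0=c^{-1}H'''(0)[\mathbf e_0,\mathbf e_0,\mathbf e_0]=2m_e\alpha_0^3\,(c+\mathsf c_e'(1))>0 .$$

### 7.2. Function classes

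Let $\mathcal B$ be the class of smooth functions whose derivatives are moderate in $L^\infty$. Let $\mathcal S\subset\mathcal B$ consist of those whose derivatives are also moderate in $L^\infty_tL^2_x$.

For $j\in\mathbb Z$, let $\mathcal L^j$ be the class of smooth functions supported in $\{|y'|\le r/2,\ -1\le\zeta\le\ell(t)\}$ such that
$$
|\partial_{t,y'}^\alpha\partial_\zeta^kf|\le a^{-C}
\begin{cases}\ell(t)^{j-k},&|\zeta|\le\ell(t),\\[2pt]|\zeta|^{\max(j-k,0)},&\zeta\le-\ell(t).\end{cases}
$$
All these bounds are required only up to a finite order. Each operation below loses a bounded number of derivatives, and we count them at the end of the section.

The definitions give

$$
\begin{gathered}
\mathcal L^{j+1}\subset\mathcal L^j,\qquad\mathcal B\mathcal L^j\subset\mathcal L^j,\qquad\mathcal L^i\mathcal L^j\subset\mathcal L^{i+j},\\
\partial_\zeta\mathcal L^j\subset\mathcal L^{j-1},\qquad\zeta\mathcal L^j\subset\mathcal L^{j+1},\qquad\ell_0\mathcal L^j\subset\mathcal L^{j+1}.
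\end{gathered}\tag{7.2}
$$

For $j\ge0$, an element of $\mathcal L^j$ satisfies the bounds of $\mathcal S$ up to order $j$.

Fix a cutoff $\chi_1(\zeta)$ equal to $1$ for $\zeta\ge-1/2$ and to $0$ for $\zeta\le-1$. Set $\mathcal If=-\chi_1\int_\zeta^1f$. For $j\ge-1$, the operator $\mathcal I$ maps $\mathcal L^j$ to $\mathcal L^{j+1}$. The difference $\partial_\zeta\mathcal If-f$ is supported in $\zeta\le-1/2$, so it belongs to every $\mathcal L^i$. The same holds for all errors caused by $\chi_1$ below.

For scalar $g\in\mathcal L^j$ and vector-valued $\Phi\in\mathcal L^{j+1}$, Section 7.1 yields

$$
\begin{gathered}
L(g\mathbf r)\in(\partial_\zeta g)\,\mathbf e+\mathcal L^j,\qquad\mathcal M(g\mathbf r)\in\mathcal L^j,\\
\mathbf l\cdot\mathcal M(g\mathbf r)\in(\partial_t+\kappa\zeta\partial_\zeta)g+\mathcal L^{j+1},\qquad\mathcal M\Phi\in\mathcal A_0\partial_\zeta\Phi+\mathcal L^{j+1}.
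\end{gathered}\tag{7.3}
$$

### 7.3. The leading profile

Let $\theta=\zeta/\ell(t)$. We solve the Burgers equation
$$\partial_t\sigma+\beta\,(\ell_0/\ell)^2\sigma\,\partial_\theta\sigma=0,\qquad\sigma|_{t=0}=\sigma_0:=a^2\chi_2(y'/r)\chi_3(\theta)\arctan(\theta/a^3).$$
The cutoffs take values in $[0,1]$. The function $\chi_2$ is supported in the disc of radius $1/2$ and equals $1$ on the disc of radius $1/4$. The function $\chi_3\in C_c^\infty(-1,1)$ equals $1$ near $0$. Thus
$$-Ca^2\le\partial_\theta\sigma_0\le2/a,\qquad\partial_\theta\sigma_0(0,0)=1/a .$$
The characteristics are

$$\theta=\theta_0+\tau\sigma_0(y',\theta_0),\qquad\tau=\int_0^t\beta\,(\ell_0/\ell)^2\le CT. \tag{7.4}$$

Since $a^2T\to0$, we have $\partial\theta/\partial\theta_0\ge1/2$. So $\sigma$, the characteristic map and its inverse are smooth on $[0,T]$, with moderate derivatives. Also, $\sigma$ stays supported in $|\theta|<1$.

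Define
$$\mathsf p=\ell_0^2\ell^{-1}\sigma\in\ell_0^2\mathcal L^{-1}\subset\mathcal L^1,\qquad g_0=\mathcal I\mathsf p\in\ell_0^2\mathcal L^0 .$$
Integrating the Burgers equation in $\theta$ gives

$$(\partial_t+\kappa\zeta\partial_\zeta)g_0+\tfrac12\beta\mathsf p^2=0\qquad(\zeta\ge-1/2). \tag{7.5}$$

Let $\tau_0(t)=\int_0^t(\ell_0/\ell)^2$, so that $\tau_0\asymp\tau$. Along characteristics, $\partial_\theta\sigma=\partial_\theta\sigma_0/(1+\tau\partial_\theta\sigma_0)$. Therefore

$$\int_0^T\|\partial_\zeta\mathsf p\|_\infty\,dt\le C\int_0^T\Big(\frac1{a+\tau_0}+a^2\Big)\tau_0'\,dt\le C\log(1/a). \tag{7.6}$$

**Lemma 7.1.** *Let $j\ge0$ and $f\in\mathcal L^j$. If*
$$(\partial_t+\kappa\zeta\partial_\zeta+\beta\mathsf p\,\partial_\zeta)g=f,\qquad g|_{t=0}=0,$$
*then $\chi_1g\in\mathcal L^j$.*

*Proof.* In the variable $\theta$, the characteristics are (7.4). They preserve the regions $\theta\ge1$, $|\theta|\le1$ and $\theta\le-1$. In the first region, $g=0$.

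In the second, the $(t,y',\theta)$-derivatives of $f$ at time $s\le t$ are at most $a^{-C}\ell(s)^j\le a^{-C}\ell(t)^j$. Integration along characteristics gives bounds of the same form for $g$.

In the third region,
$$g=\int_0^tf\big(s,y',\zeta\ell(s)/\ell(t)\big)\,ds,$$
and the required bounds follow from $\ell(s)\le\ell(t)$. ∎

### 7.4. Correction to arbitrary order

Call $\Psi$ **adapted** if $\Psi\in g_0\mathbf r+\ell_0^2(\mathcal L^1+\mathcal S)$. In that case

$$L\Psi\in\mathsf p\,\mathbf e+\ell_0^2(\mathcal L^0+\mathcal S). \tag{7.7}$$

Call a function **initially planar** if, on $\{t=0,\ |y|<r/4,\ |x_3|<2\}$, it and all its time derivatives are independent of $y$, and their vector components are parallel to $e_3$.

**Proposition 7.2.** *Given $P$ and $m$, there are $m_*$ and $K_0$ with the following property. For $K\ge K_0$ and small $a$, there is an adapted, initially planar $\Psi$ with $\mathcal N(\Psi)\in\ell_0^P\mathcal S$. The bounds hold for at least $m$ derivatives.*

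*Proof.* Suppose that $\Psi$ and $\Psi+\Phi$ are adapted. For large $K$, both parts of $L\Psi$ in the decomposition $\mathcal L^0+\mathcal S$ are uniformly small. By the chain rule, smooth functions of $(\bar U,L\Psi)$ then lie in $\mathcal L^0+\mathcal B$. Taylor's formula, (7.2) and (7.7) give

$$
\begin{gathered}
\mathcal N(\Psi+\Phi)-\mathcal N(\Psi)=\mathcal M\Phi-\mathcal C\,L\Phi,\\
\mathcal C=\int_0^1\mathcal Q'(L\Psi+sL\Phi)\,ds\ \in\ \mathsf p\,\mathcal Q_2[\mathbf e,\cdot\,]+\ell_0^2(\mathcal L^0+\mathcal S).
\end{gathered}\tag{7.8}
$$

We use three operations. Throughout, $n\ge2$ and $j\ge0$.

**(I) Transport.** Suppose that $\mathcal N(\Psi)=f+f_0$, with $f\in\ell_0^n\mathcal L^j$, $f_0\in\ell_0^n\mathcal S$ and $n+j\ge3$. Apply Lemma 7.1 with source $-\mathbf l\cdot f$, and add $\Phi=\chi_1g\,\mathbf r$. Then $\Phi\in\ell_0^n\mathcal L^j\subset\ell_0^2\mathcal L^1$, so $\Psi+\Phi$ is adapted.

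Since $\mathsf p\in\mathcal L^1$, the term $\mathcal CL\Phi$ lies in $\ell_0^n\mathcal L^j$. Modulo $\ell_0^n\mathcal L^{j+1}$, it equals $\mathsf p\,(\partial_\zeta g)\,\mathcal Q_2[\mathbf e,\mathbf e]$. By (7.3), the new residual is $f'+f_0$ with

$$f'\in\ell_0^n\mathcal L^j,\qquad\mathbf l\cdot f'\in\ell_0^n\mathcal L^{j+1}. \tag{7.9}$$

**(II) Integration across the front.** Given (7.9), add $\Phi=-\mathcal A_0^\#\mathcal If'\in\ell_0^n\mathcal L^{j+1}$. Modulo $\ell_0^n\mathcal L^{j+1}$, we have $\mathcal M\Phi=-f'$ and $\mathcal CL\Phi=0$. The new residual lies in $\ell_0^n(\mathcal L^{j+1}+\mathcal S)$.

**(III) Smooth correction.** Suppose that $\mathcal N(\Psi)\in\ell_0^n\mathcal S$. Solve the linear symmetric hyperbolic system $\mathcal M\Phi=-\mathcal N(\Psi)$ with $\Phi(0)=0$. The function $u=L\Phi$ satisfies
$$\partial_tu=L\big(Gu-G\mathcal N(\Psi)\big),\qquad\partial_t\Phi=G\big(u-\mathcal N(\Psi)\big).$$
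Proposition 6.1 shows that $\Phi\in\ell_0^n\mathcal S$; time derivatives are estimated from the equations. The new residual is
$$-\mathcal CL\Phi\in\ell_0^{n+2}(\mathcal L^{-1}+\mathcal S)\subset\ell_0^{n+1}(\mathcal L^0+\mathcal S).$$

Begin with $\Psi=g_0\mathbf r$. By (7.2), $\mathcal Q(L\Psi)\in\frac12\mathsf p^2\mathcal Q_2[\mathbf e,\mathbf e]+\ell_0^2\mathcal L^1$. Hence (7.3) and (7.5) show that $\mathcal N(\Psi)$ satisfies (7.9) with $(n,j)=(2,0)$. Apply (II), and then alternate (I) and (II) until $j$ reaches a large value $j_2$. The residual now lies in $\ell_0^2\mathcal S$ with $j_2$ derivatives. Apply (III), and repeat for $n=3,\dots,P$, stopping before the last application of (III).

To have enough derivatives at each stage, choose successively $j_P,j_{P-1},\dots,j_2$, and then $m_*$. These choices, and all the exponents in the moderate bounds, are independent of $K$. We can therefore choose $K_0$ afterwards.

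Finally, $g_0\mathbf r$ is initially planar. Near the set in that definition, $\bar U$ vanishes and the coordinates are $(t,y,x_3-ct)$. Each of (I)–(III) therefore preserves initial planarity. So does the splitting of a nonlinear expression into $\mathcal L^j+\mathcal S$, if we define its $\mathcal S$ part by setting the $\mathcal L$ parts of its arguments to zero. ∎

## 8. Proof of Theorem 1(a)

Fix $N\ge4$. We choose the parameters in this order: $P=P(N)$; then $m_*$ and a large $K$, using Proposition 7.2 with $m=N+3$; then $M=KP$; and finally $a$. Put $U_{\rm app}=\bar U+L\Psi$.

**Step 1: bounds on the approximate solution.** By (7.1), (7.7) and (B1), for large $K$,

$$\|U_{\rm app}\|_\infty=o(1),\qquad\|U_{\rm app}\|_{L^\infty H^{N+1}}\le\ell_0^{-N-1},\qquad T\|\operatorname{Res}(U_{\rm app})\|_{L^\infty H^2}\le\ell_0^{P-1}. \tag{8.1}$$

Differentiating (7.7) gives $|\nabla_{t,x}L\Psi|\le C|\partial_\zeta\mathsf p|+\ell_0a^{-C}$. By (7.6), (4.2) and (B2),

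$$\int_0^T\|\nabla_{t,x}U_{\rm app}\|_\infty\,dt\le C_*\log(1/\ell_0). \tag{8.2}$$

Only $\kappa W$ and $\mathsf p$ contribute to $C_*$, so this constant is independent of $P$ and $K$. Since $\ell(T)=1/4$, we also have

$$\|U_{\rm app}(T)\|_{H^N}\le O(A)+\ell_0^2a^{-C}=O(A). \tag{8.3}$$

**Step 2: an exact solution.** Let $U$ solve (1.1) with the smooth admissible data $U(0)=\bar U_0+L\Psi(0)$. Consider an interval on which $\|U-U_{\rm app}\|_{H^N}\le\ell_0$. By (8.1) and the equation, $U$ satisfies (8.2) there with constant $2C_*$. Lemma 2.1 gives
$$\|U-U_{\rm app}\|_{H^{N+1}}\le\ell_0^{-C_1},\qquad\|U-U_{\rm app}\|_{2}\le\ell_0^{P-C_1},$$
where the integer $C_1$ depends only on $N$ and the system. Choose $P=(N+1)(C_1+2)$. Interpolation gives $\|U-U_{\rm app}\|_{H^N}\le C\ell_0^2$, which closes the bootstrap. Thus $U$ exists on $[0,T]$ and is uniformly small. By (8.3),

$$\|U(T)\|_{H^N}=O(A). \tag{8.4}$$

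**Step 3: a singularity just before time zero.** On $|x|\le r/5$ we have $U(0)=L\Psi(0)$. These data depend only on $x_3$, and their vector components are parallel to $e_3$. Moreover, by (7.7),
$$\partial_3U(0,0)=a^{-1}\mathbf e_0+o(1).$$
We claim that, for a suitable $C_2$, no $C^2$ solution with these data exists in the cone
$$\{-C_2a\le t\le0,\quad|x|\le r/5-2|t|\}.$$
Note that $a=o(r)$.

Suppose that such a solution exists. As long as it is small, uniqueness in cones shows that it is invariant under translations in $y$ and rotations about the axis. It is therefore a longitudinal plane wave. Put
$$\mathsf R_s^\pm=v_{s,3}\pm\int_1^{n_s}\frac{\mathsf c_s(n)}n\,dn,\qquad\lambda_s^\pm=v_{s,3}\pm\mathsf c_s(n_s).$$
The equations become
$$(\partial_t+\lambda_s^\pm\partial_3)\mathsf R_s^\pm=\frac{\iota_s}{m_s}E_3,\qquad\partial_tE_3=-\sum_s\iota_sn_sv_{s,3},\qquad\partial_3E_3=\rho_i-\rho_e ,$$
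and $B$ is constant in time. Integration along characteristics shows that the solution remains $o(1)$. By continuity, this description holds in the whole cone.

Now drop the index $e$. Let a dot denote differentiation along the $\lambda^+$ characteristic through the origin, and let the subscripts $\pm$ denote partial derivatives in $\mathsf R^\pm$. Choose $\psi(\mathsf R^+,\mathsf R^-)$ with $\psi_-=\lambda^+_-/(\lambda^+-\lambda^-)$. Since
$$\dot{\mathsf R}^-=(\lambda^+-\lambda^-)\partial_3\mathsf R^--E_3/m_e,$$
the quantity $\mathsf z=e^\psi\partial_3\mathsf R^+$ satisfies
$$\dot{\mathsf z}=-\lambda^+_+e^{-\psi}\mathsf z^2+O(1+|\mathsf z|).$$
Here $\lambda^+_+=\frac12(1+\mathsf c_e'(1)/c)+o(1)$ is positive, and $\mathsf z(0)\ge1/(Ca)$. Hence $\mathsf z$ tends to infinity within a negative time of length at most $Ca$. This proves the claim.

**Step 4: time reversal.** Let $\tilde U$ be $U(T)$ with the signs of $v_e,v_i,B$ reversed, and set
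$$U_0=\mathcal K_{2T+2}\tilde U.$$
These data are admissible, smooth, and supported in $|x|\le4T+4$. Now $K$ is fixed in terms of $N$. By (8.4) and Lemma 2.2, $\|U_0\|_{H^N}\le C_3A$ with $C_3=C_3(N)$.

Take any solution whose data agree with $U_0$ on $|x|\le2T+2$, and suppose that it exists up to time $T+1$. By uniqueness in cones, at time $T$ it agrees on $|x|\le2$ with the reversal of $U(0)$. Its continuation beyond time $T$ contradicts Step 3. Therefore $T^*\le T+1$.

Since $A^2=Ka\log(1/a)$, for each small $\varepsilon$ we can choose $a$ with $C_3A=\varepsilon$. Then $\log(1/a)\le3\log(1/\varepsilon)$, and
$$T=\frac{K^2\log^2(1/a)}{A^2}\le9K^2C_3^2\,\Theta(\varepsilon).$$
This proves Theorem 1(a). ∎

**Proof of Corollary 2.** For the first statement we may assume $\alpha\ge0$. The support bound gives $\|\langle x\rangle^\alpha U_0\|_{H^N}\lesssim\varepsilon\,\Theta(\varepsilon)^\alpha$, which tends to zero when $\alpha<1/2$.

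For the second, approximate the given data $V$ by $\mathcal K_RV$ and add a sufficiently distant translate of $U_0$. The last assertion of Theorem 1(a) applies.

For the third, take $\varepsilon=C'D^{-1/2}\log D$ with $C'$ large. The ball in Theorem 1(a) then fits in one period, and we periodize $U_0$. The argument of Step 4 is local, so it applies to the periodic solution. ∎

## References

[BC1] N. Besse, C. Cheverry, *The incompressible limit of the Euler–Maxwell two-fluid system*, arXiv:2511.17159.

[BC2] N. Besse, C. Cheverry, *The fast limit model associated with the Euler–Maxwell two-fluid system*, arXiv:2607.00749.

[GIP] Y. Guo, A. D. Ionescu, B. Pausader, *Global solutions of the Euler–Maxwell two-fluid system in 3D*, Ann. of Math. 183 (2016).

[GM] P. Germain, N. Masmoudi, *Global existence for the Euler–Maxwell system*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[GP] Y. Guo, B. Pausader, *Global smooth ion dynamics in the Euler–Poisson system*, Comm. Math. Phys. 303 (2011).

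[Gra] M. Grassin, *Global smooth solutions to Euler equations for a perfect gas*, Indiana Univ. Math. J. 47 (1998).

[Gre] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[GT] Y. Guo, A. S. Tahvildar-Zadeh, *Formation of singularities in relativistic fluid dynamics and in spherically symmetric plasma dynamics*, Contemp. Math. 238 (1999).

[Guo] Y. Guo, *Smooth irrotational flows in the large to the Euler–Poisson system in $\mathbb R^{3+1}$*, Comm. Math. Phys. 195 (1998).

[HK] J. K. Hunter, J. B. Keller, *Weakly nonlinear high frequency waves*, Comm. Pure Appl. Math. 36 (1983).

[IL] A. D. Ionescu, V. Lie, *Long term regularity of the one-fluid Euler–Maxwell system in 3D with vorticity*, arXiv:1611.03756.

[IP] A. D. Ionescu, B. Pausader, *Global solutions of quasilinear systems of Klein–Gordon equations in 3D*, J. Eur. Math. Soc. 16 (2014).

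[IPT] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

[KWYY] S. Klainerman, Q. Wang, S. Yang, P. Yu, *Inevitable shock formation for 3-D compressible Euler flows*, arXiv:2608.09843.

[Lax] P. D. Lax, *Development of singularities of solutions of nonlinear hyperbolic partial differential equations*, J. Math. Phys. 5 (1964).

[LG] J.-Y. Lu, J. F. Greenleaf, *Nondiffracting X waves: exact solutions to free-space scalar wave equation and their finite aperture realizations*, IEEE Trans. Ultrason. Ferroelectr. Freq. Control 39 (1992).

[LMMT] B. Langella, A. Maspero, F. Murgante, S. Terracina, *Transfer of energy for pure-gravity water waves with constant vorticity*, arXiv:2604.08343.

[Maj] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[MM] A. Maspero, F. Murgante, *One dimensional energy cascades in a fractional quasilinear NLS*, arXiv:2408.01097.

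[QZ] Y. Qiu, L. Zhao, *Shock formation of 3D Euler–Poisson system for electron fluid with steady ion background*, arXiv:2108.09972.

[Sch] T. Schottdorf, *Global existence without decay for quadratic Klein–Gordon equations*, arXiv:1209.1518.

[Ser] D. Serre, *Solutions classiques globales des équations d'Euler pour un fluide parfait compressible*, Ann. Inst. Fourier 47 (1997).

[Sid] T. C. Sideris, *Formation of singularities in three-dimensional compressible fluids*, Comm. Math. Phys. 101 (1985).

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
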